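# The Spectral Threshold for Sampling Ising Models with Large Negative Eigenvalues

Claude

*Autonomous unpublished manuscript*

## Abstract

Glauber dynamics samples an Ising model quickly when the spectrum of its interaction matrix has width less than one. Large negative eigenvalues are often harmless, but it has not been known how large they may be in general. We answer this question up to a constant factor in the threshold. If the zero-diagonal interaction matrix has spectrum in $[-K,\,c/\log K]$, then entropy tensorizes with an absolute constant, for any number of spins and any external field. Glauber dynamics therefore mixes in nearly linear time. If $K$ is large and the spectrum may range over $[-K,\,13/\log K]$, then no polynomial-time sampler exists unless NP = RP. Earlier criteria cover a largest eigenvalue of order $K^{-1/2}$. Our proof augments the spins with Gaussian noise and establishes a Poincaré inequality of order about $\log K$ by induction on the number of spins. We give applications to lattice models and to posterior sampling.

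## 1 Introduction

**Motivation.** Spectral conditions are among the few general guarantees for sampling spin systems with dense or frustrated interactions. The basic one bounds the difference between the extreme eigenvalues of the interaction matrix, so it charges equally for both ends of the spectrum. The two ends act differently, however. A positive eigenvalue rewards a collective fluctuation of the spins, while a negative eigenvalue suppresses one.

It is therefore natural to hope for a one-sided condition. Does a small largest eigenvalue make sampling easy, whatever the rest of the spectrum? If not, how must it shrink as the smallest eigenvalue $-K$ becomes more negative?

**Related literature.** Positive results are of three kinds. The first assumes spectral width less than one. Bauerschmidt and Bodineau (2019) proved a log-Sobolev inequality under this assumption, and Eldan et al. (2022) a spectral gap. Anari et al. (2022) and Chen and Eldan (2022) proved optimal mixing.

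The second allows a few negative outliers. Koehler et al. (2022) give an algorithm whose cost is exponential in their total size. Anari et al. (2024) treat an outlier along the all-ones vector. Mikulincer and Sohn (2025) treat one delocalized outlier of size $n^{1-\Omega(1)}$, where $n$ is the number of spins.

The third is closest to our work. Guo, Spielman and Zhang (2026) prove a spectral gap whenever $\lambda_{\max}(\tanh J)<1$, where $\tanh$ is applied to each entry of the interaction matrix $J$; see also Wang (2026). As a guarantee in terms of the spectrum of $J$, this reaches $\lambda_{\max}(J)\asymp K^{-1/2}$ and no further (Section 2).

On the negative side, Galanis et al. (2024) proved the conjecture of Kunisky (2024) that sampling is NP-hard at every width above one. Their instances have $\lambda_{\max}(J)>1$. These results leave open the range between $K^{-1/2}$ and $1$.

**Our contribution.** We show that the threshold has order $1/\log K$. Below it, Glauber dynamics mixes in nearly linear time, with no condition on the number of negative eigenvalues or on their eigenvectors (Corollary 3.2). Above it, sampling is NP-hard (Theorem 3.6). In particular, no bound on $\lambda_{\max}(J)$ alone suffices, but a bound $\lambda$ permits negative eigenvalues of size $e^{c/\lambda}$. The condition does not involve $n$, so it applies in the thermodynamic limit. It also tolerates an additional positive semidefinite interaction of norm less than one (Theorem 3.1). All proofs are in the supplemental materials.

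## 2 Problem Setup

For a symmetric matrix $J$ and a field $h\in\mathbb R^n$, let
$$\mu_{J,h}(x)\propto\exp\left(\tfrac12x^\top Jx+h\cdot x\right),\qquad x\in\{\pm1\}^n.$$
The diagonal of $J$ does not affect this law. We write $\|\cdot\|$ for the operator norm, and $|\cdot|$ for the Euclidean norm of a vector or tensor.

**Glauber dynamics.** Each step resamples a uniformly chosen spin given the others. For $f\ge0$ let $\operatorname{Ent}f=\mathbb E f\log f-\mathbb Ef\log\mathbb Ef$. Let $\operatorname{Ent}_Sf$ be the expectation of the same quantity computed conditionally on $x_{S^c}$. The law satisfies *approximate tensorization* with constant $C_*$ if
$$\operatorname{Ent}f\le C_*\sum_{i=1}^n\operatorname{Ent}_if\qquad\text{for all }f\ge0.\tag{1}$$
Linearizing gives the same inequality for variances. Inequality (1) also implies that each step contracts relative entropy by the factor $1-1/(C_*n)$. By Pinsker's inequality, the chain is within total variation distance $\zeta$ of its target, from any start, after
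$$\left\lceil C_*n\log\left(n(1+\|J\|+2\|h\|_\infty)/\zeta^2\right)\right\rceil\tag{2}$$
steps.

**The interaction.** We make two assumptions.

**Assumption 1.** Off the diagonal, $J=P-M$ with $P,M\succeq0$. For some $\kappa>0$,
$$\max_iM_{ii}\le\kappa\qquad\text{and}\qquad\kappa\log(2+\|M\|)\le c,$$
where $c$ is the absolute constant of Theorem 3.1.

**Assumption 2.** $\alpha:=(1+\kappa/c)\|P\|<1$.

If $J$ has zero diagonal and spectrum in $[-K,\lambda]$, we may take $P=0$, $M=\lambda I-J$ and $\kappa=\lambda$.

**The barrier at $K^{-1/2}$.** For such a matrix, $|J_{ij}|\le\lambda$ and $\sum_jJ_{ij}^2\le\lambda(K+\lambda)$. Hence $\|\tanh J-J\|\le\lambda^2(K+\lambda)/3$, and the criterion of Guo, Spielman and Zhang applies when $\lambda$ and $\lambda^2K$ are small.

It can fail beyond this range. Take $J_{ij}=-\lambda\cos(2\pi(i-j)/n)$ for $i\ne j$, with $n\ge7$, so that $K\approx\lambda n/2$. The third Fourier mode is an eigenvector of $\tanh J$ with eigenvalue $\tanh\lambda+n\lambda^3(1/24+O(\lambda^2))$. For small $\lambda$, this exceeds one once $\lambda^2K$ is large.

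## 3 Sampling under a One-Sided Spectral Condition

### 3.1 A Dimension-Free Mixing Criterion

**Theorem 3.1.** *There is an absolute constant $c\in(0,1)$ such that, under Assumptions 1 and 2, the law $\mu_{J,h}$ satisfies (1) with $C_*=100/(1-\alpha)$ for every $n$ and $h$.*

**Corollary 3.2.** *Let $K\ge2$, and let $J$ have zero diagonal and spectrum in $[-K,\,c/(3\log K)]$. Then (1) and (2) hold with $C_*=100$ for every $h$.*

The corollary follows because $\log(3+K)\le3\log K$. Apart from the value of the constant $100$, Theorem 3.1 contains the spectral width condition and the main theorem of Mikulincer and Sohn (2025).

The proof has an integer parameter $L$, at least of order $\log\|M\|$. Put $\delta=c_0/L$, where $c_0$ is a small absolute constant.

**Definition 3.3.** An *admissible system* consists of a field $h$ and a matrix $A$ with columns $a_1,\dots,a_n\in\mathbb R^d$ such that
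$$|a_i|^2\le\delta,\qquad(\delta/2)I\preceq A^\top A\preceq e^LI.$$
Its law is $\mu_h(x)\propto\exp(-|Ax|^2/2+h\cdot x)$. We set $Y=Ax$ and $X=Y+\xi$, where $\xi$ is an independent standard Gaussian vector.

The main step is a high-order Poincaré inequality for the augmented variable $X$.

**Proposition 3.4.** *Let $L$ exceed an absolute constant. For every admissible system, every $1\le j\le L$, and every polynomial $F$ with $\mathbb E\nabla^lF(X)=0$ for $0\le l<j$,*
$$\|F(X)\|_2\le e^{22L}L^{-j/2}\,\|\nabla^jF(X)\|_2.\tag{3}$$

The proof uses the fact that $Y$ is a sum with one short term per spin. Conditioning on a spin merely translates a linear tilt of the others. This gives an exact difference equation for tilted expectations. Up to Taylor degree $O(L)$, the equation is a small perturbation of a coercive linear system, whatever the size of $A$.

The norm of $A$ enters only through the higher degrees, and (3) for $n-1$ spins makes those exponentially small. Stochastic localization then recovers (3) for $n$ spins with the same constant. The same equation yields a covariance bound.

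**Proposition 3.5.** *Let $L$ exceed an absolute constant, and let $M\succeq0$ satisfy $M_{ii}\le\delta/4$ and $\|M\|\le e^L/3$. Then under $\mu_{-M,h}$, for every $h$,*
$$\operatorname{Cov}(x)\preceq(1+1/L)\operatorname{diag}(\operatorname{Var}x_i).$$

Because the excess is only $1/L$, we can freeze all but an $e^{-3L}$ fraction of the spins at constant cost. Most of the remaining spins interact weakly, and Theorem 3.1 follows.

### 3.2 Sharpness of the Criterion

**Theorem 3.6.** *Fix a sufficiently large $K$. Consider zero-field models whose interaction matrix has zero diagonal and spectrum in $[-K,\,13/\log K]$.*

*(a) For infinitely many $n$, Glauber dynamics has mixing time $e^{\Omega(n)}$ on some such model.*

*(b) Unless NP = RP, no randomized polynomial-time algorithm samples all such models within total variation distance $1/4$. This holds even if the number of nonzero entries per row is bounded in terms of $K$.*

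The construction forces many groups of spins to have nearly equal sums. Each group has odd size, so its sum cannot vanish. Once the group size is exponential in $1/\lambda$, this parity effect outweighs entropy and breaks the spin-flip symmetry.

## 4 Lattice Models with Positive Definite Potentials

Let $v$ be an even summable function on $\mathbb Z^d$ with nonnegative Fourier transform. Consider spins with energy $\frac12\sum_{i,j}v(i-j)x_ix_j$ in a finite region. The matrix $M_{ij}=v(i-j)$ is positive semidefinite, and a boundary condition acts as a field. Theorem 3.1 gives (1), uniformly in the region and the boundary condition, whenever
$$v(0)\log\Big(2+\sum_i|v(i)|\Big)\le c.$$
For $v(i)=\beta e^{-|i|^2/\ell^2}$ with $\ell\ge2$, this allows $\beta$ of order $1/(d\log\ell)$. In fixed dimension, the spectral width condition requires $\beta=O(\ell^{-d})$.

## 5 Gaussian Observation of an Additive Statistic

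Let $x_1,\dots,x_n$ be independent, with arbitrary laws on standard Borel spaces. Suppose we observe $s=\sum_it_i(x_i)+\xi$ in $\mathbb R^d$, where $\xi$ is standard Gaussian. Linear regression with a bounded product prior is an example.

**Corollary 5.1.** *Suppose that for all $x,x'$, the matrix with columns $t_i(x_i)-t_i(x_i')$ has squared column norms at most $\kappa$ and squared operator norm at most $K$. If $\kappa\log(2+K)\le c$, then for every $s$ the random-scan Gibbs sampler for the posterior has spectral gap at least $1/(200n)$.*

## 6 Discussion

For interaction spectrum in $[-K,\lambda]$, worst-case sampling changes from easy to hard at $\lambda\asymp1/\log K$. Glauber dynamics attains this threshold up to a constant factor.

Our results have three limitations. First, the constant $c$ is very small, and we do not know whether the critical value of $\lambda\log K$ converges. Second, the difference equation relies on the energy being quadratic, so other convex penalties would need a new argument. Third, for general state spaces we obtain a spectral gap, but not tensorization of entropy.

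## References

- R. Adamczak and P. Wolff (2015). Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. *Probab. Theory Related Fields* 162.
- P. Alimonti and V. Kann (2000). Some APX-completeness results for cubic graphs. *Theoret. Comput. Sci.* 237.
- N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong (2022). Entropic independence: optimal mixing of down-up random walks. *STOC*.
- N. Anari, F. Koehler and T.-D. Vuong (2024). Trickle-down in localization schemes and applications. *STOC*.
- K. Balasubramanian and S. Kasiviswanathan (2026). A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.
- R. Bauerschmidt and T. Bodineau (2019). A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276.
- Y. Chen and R. Eldan (2022). Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS*.
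- R. Eldan (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23.
- R. Eldan, F. Koehler and O. Zeitouni (2022). A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields* 182.
- A. Galanis, A. Kalavasis and A. V. Kandiros (2024). On sampling from Ising models with spectral constraints. arXiv:2407.07645.
- J. Ginibre (1970). General formulation of Griffiths' inequalities. *Comm. Math. Phys.* 16.
- H. Guo, D. A. Spielman and X. Zhang (2026). Subgaussian vector balancing by an Ising model. arXiv:2610.18639.
- F. Koehler, H. Lee and A. Risteski (2022). Sampling approximately low-rank Ising models: MCMC meets variational methods. *COLT*.
- D. Kunisky (2024). Optimality of Glauber dynamics for general-purpose Ising model sampling and free energy approximation. *SODA*.
- M. Ledoux and M. Talagrand (1991). *Probability in Banach Spaces*. Springer.
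- D. Mikulincer and Y. Sohn (2025). Fast mixing in Ising models with a negative spectral outlier via Gaussian approximation. arXiv:2512.22803.
- A. Sly (2010). Computational transition at the uniqueness threshold. *FOCS*.
- J. A. Tropp (2009). Column subset selection, matrix factorization, and eigenvalue optimization. *SODA*.
- S. Wang (2026). Optimal mixing of Glauber dynamics for the Sherrington–Kirkpatrick model at $\beta<1/2$. arXiv:2608.22159.

# Supplemental Materials

## S-1 Notation and Standard Facts

**Constants.** Fix a small absolute $\varepsilon>0$, and then let $L$ be sufficiently large. The letter $C$ denotes absolute constants independent of both. Put
$$R=\sqrt L,\qquad r=e^{-48}R,\qquad N=200L,\qquad\delta=(\varepsilon r/N)^2,$$
$$\Gamma=e^{22L},\qquad\Lambda=(R/r)^L=e^{48L}.$$
This defines $c_0=\delta L$. We have $r\ge1$, $R\sqrt\delta\le\varepsilon$ and $\Gamma\Lambda2^{-N}\le e^{-68L}$. Admissibility gives $|b|\le\sqrt{2/\delta}\,|Ab|$ for all $b$. Functions may be tensor-valued.

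**Gaussian facts.** For a polynomial $G$, let $\bar G(y)=\mathbb EG(y+\xi)$ and $\|G\|_2=\|G(X)\|_2$. The Hermite expansion gives
$$\mathbb E|G(y+\xi)|^2=\sum_k\frac{|\nabla^k\bar G(y)|^2}{k!},\qquad\text{so}\qquad\|\nabla^k\bar G(Y)\|_2\le\sqrt{k!}\,\|G\|_2.\tag{S1}$$
We often use $(k+l)!\le2^{k+l}k!\,l!$ and $\sum_ks^k/\sqrt{k!}\le\sqrt2e^{s^2}$. For a polynomial $f$, define
$$[f]=\sum_k\frac{R^k}{k!}\|\nabla^kf(Y)\|_2.$$
The preceding bounds give
$$[\nabla^l\bar G]\le\sqrt2\,e^{2L}2^{l/2}\sqrt{l!}\,\|G\|_2.\tag{S2}$$

**Taylor norms.** For a real-analytic $F$ on $\mathbb R^d$, write $F_k=\nabla^kF(0)/k!$. Thus $|(\nabla F)_{k-1}|=k|F_k|$. For positive weights $v=(v_k)$, set
$$\|F\|_v^2=\sum_kv_k^2|F_k|^2,\qquad\|F\|_{v,1}=\sum_kv_k|F_k|.$$
The subscripts $4r$ and $8r$ stand for the weights $(4r)^k$ and $(8r)^k$. Note that $\|\nabla F\|_{4r}\le\|F\|_{8r,1}$. Our other weights are
$$W_k=R^{\min(k,L)}r^{(k-L)_+},\qquad V_k=\max\{W_k,(8r)^k\},\qquad W^l_k=\frac{k!\,W_{k+l}}{(k+l)!}\quad(0\le l\le N).$$
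They satisfy $W^0=W$, $W_k\ge r^k$ and $W_k^l\le\Lambda r^{k+l}/l!$.

The ratios $W_k/W_{k-1}$ are nonincreasing. Hence all these weights satisfy $v_{k+m}\le V_kv_m$. For scalar $q$, Young's inequality gives
$$\|qF\|_v\le\|q\|_{V,1}\|F\|_v,\qquad\|qF\|_{v,1}\le\|q\|_{V,1}\|F\|_{v,1}.\tag{S3}$$

Let $v$ be $V$ or $W^l$, let $|a|\le\sqrt\delta$, and suppose $\|F\|_{4r}$ and $\|F\|_v$ are finite. Then
$$\|F(\cdot+a)-F\|_v\le3\varepsilon\|F\|_v+\sum_{m>N}2^mv_m|F_m|.\tag{S4}$$
To see this, note that $kv_{k-1}/v_k\le(k+N)/r$. For $m\ge N$, the operator $\partial_a$ therefore has norm at most $2\varepsilon m/N$ on polynomials of degree at most $m$. So $e^{\partial_a}-1$ has norm at most $e^{2\varepsilon m/N}-1$ there. Apply this to the part of $F$ of degree at most $N$, and separately to each higher homogeneous part.

**Adding a positive interaction.** The next lemma is due to Chen and Eldan (2022). Its last assertion uses the argument of Bauerschmidt and Bodineau (2019).

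**Lemma S1.** *Let $P\succeq0$. Suppose that every $\mu_{J,h}$ satisfies $\operatorname{Ent}f\le\sum_iC_i\operatorname{Ent}_if$, and that $\operatorname{Cov}(\mu_{J+tP,h})\preceq\chi(t)I$ for all $h$ and $t\in[0,1]$. Then every $\mu_{J+P,h}$ satisfies the same entropy inequality with the extra factor $\exp(\|P\|\int_0^1\chi)$.*

*If $\operatorname{Cov}(\mu_{J,h})\preceq\chi_0I$ for all $h$ and $\chi_0\|P\|<1$, the factor may be taken to be $(1-\chi_0\|P\|)^{-1}$.*

*Proof.* Draw $x\sim\mu_{J+P,h}$ and observe $tP^{1/2}x+B_t$, where $B$ is a Brownian motion. The posterior $\nu_t$ has interaction $J+(1-t)P$. By Itô's formula,
$$\frac d{dt}\mathbb E\operatorname{Ent}_{\nu_t}f=-\frac12\mathbb E\frac{|P^{1/2}\operatorname{Cov}_{\nu_t}(f,x)|^2}{\nu_tf}\ge-\|P\|\chi(1-t)\,\mathbb E\operatorname{Ent}_{\nu_t}f.$$
The inequality follows from the variational formula for entropy, since the covariance bound on all tilts makes $\nu_t$ subgaussian with variance proxy $\chi(1-t)$. Integrate and apply the hypothesis to $\nu_1$. Conditioning on the observation can only decrease $\operatorname{Ent}_if$ on average, so the first assertion follows.

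For the second, $\mu_{J+tP,h}$ is a mixture of the laws $\mu_{J,h+(tP)^{1/2}y}$. The law of $y$ is $(1-t\chi_0\|P\|)$-strongly log-concave. The Brascamp–Lieb inequality and the law of total variance give $\chi(t)=\chi_0/(1-t\chi_0\|P\|)$. ∎

## S-2 Proofs in Section 3.1

### S-2.1 The high-order Poincaré inequality

For an admissible system, a function $g$ of the spins, and a polynomial $f$, define
$$\langle g\rangle_z=\frac{\mathbb E\,ge^{z\cdot Y}}{\mathbb E\,e^{z\cdot Y}},\qquad\Psi_f(z)=\langle f(Y-z)\rangle_z.$$
The tilted law has weight $\exp(-|Y-z|^2/2+h\cdot x)$. We write $\operatorname{Cov}_z$ for its covariance.

We prove two statements by induction, for all admissible systems with $n$ spins.

- **H1($n$).** Inequality (3) holds.
- **H2($n$).** $\operatorname{Cov}(Y)\preceq4I$, and $p_a(z)=(\operatorname{Cov}_z(Y)-I)a$ satisfies $\|p_a\|_W\le3|a|$ for every $a\in\mathbb R^d$.

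For $n=0$ we have $Y=0$. Then H2 is immediate, and H1 follows from (S1) and $1/\sqrt{j!}\le e^{L/2}R^{-j}$. From now on assume H1($n-1$) and H2($n-1$), and consider systems with $n$ spins.

Let $\pi_i^\pm(z)$ be the tilted probability that $x_i=\pm1$, and let $q_i^\pm(z)=\pi_i^\pm(0)/\pi_i^\pm(z)$.

**Lemma S2.** *Both $\|q_i^\pm-1\|_{V,1}$ and $\|1/q_i^\pm-1\|_{V,1}$ are at most $C\varepsilon$. Moreover,*
$$\|\langle g\rangle\|_{8r,1}\le4\Gamma\|g\|_2,\qquad\|\Psi_f\|_{8r,1}+\|\Psi_{\nabla f}\|_{8r,1}\le8\Gamma[f].\tag{S5}$$

*Proof.* First consider a system with $n-1$ spins. We iterate the Poincaré inequality on polynomials, as in Adamczak and Wolff (2015). The link between tilts and Appell polynomials also appears in Balasubramanian and Kasiviswanathan (2026).

For a symmetric $k$-tensor $T$, let $Q_T(y)$ be the inner product of $T$ with the $k$th Taylor coefficient of $z\mapsto e^{z\cdot y}/\mathbb Ee^{z\cdot X}$. Then $\mathbb E\nabla^lQ_T(X)=0$ for $l<k$, and $\nabla^kQ_T=T$. Applying (3) in blocks of at most $L$ derivatives gives
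$$\|Q_T\|_2\le\Gamma^{\lceil k/L\rceil}R^{-k}|T|\le\Gamma(e^{26}r)^{-k}|T|.$$
Since $T\cdot\langle g\rangle_k=\mathbb E\,gQ_T(X)$, where $\langle g\rangle_k$ is the $k$th Taylor coefficient, we get
$$|\langle g\rangle_k|\le\Gamma(e^{26}r)^{-k}\|g\|_2.\tag{S6}$$

Take $g=a\cdot(Y-\mathbb EY)$, so that $p_a=\nabla\langle g\rangle-a$. For $k\ge1$ we obtain $|(p_a)_k|\le2(k+1)\Gamma(e^{26}r)^{-k}|a|$. Therefore
$$\sum_{k>L}(8r)^k|(p_a)_k|\le|a|,\qquad\sum_{m>N}2^mV_m|(p_a)_m|\le|a|.$$
The first bound and H2 give $\|p_a\|_V\le4|a|$. The second and (S4) then give $\|p_a(\cdot+ta)\|_V\le6|a|$ whenever $|t|\le1$ and $|a|\le\sqrt\delta$.

Return to $n$ spins, and let $\vartheta=\log(\pi_i^+/\pi_i^-)$. Given $x_i=\pm1$, the other spins follow the system with spin $i$ deleted, tilted by $z\mp a_i$. With $p$ taken in that system,
$$\nabla\vartheta(z)=\langle Y-z\mid x_i=1\rangle_z-\langle Y-z\mid x_i=-1\rangle_z=-\int_{-1}^1p_{a_i}(z+ta_i)\,dt.$$
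Since $V_k\le RV_{k-1}$, Cauchy–Schwarz gives
$$\|\vartheta-\vartheta(0)\|_{V,1}\le R\Big(\sum_{k\ge1}k^{-2}\Big)^{1/2}\|\nabla\vartheta\|_V\le24\varepsilon.$$
Now $q_i^\pm=\pi_i^\pm(0)+\pi_i^\mp(0)e^{\mp(\vartheta-\vartheta(0))}$, so the first claim follows from (S3).

Next write $\langle g\rangle_z=\sum_\pm\pi_1^\pm(z)\langle g\mid x_1=\pm1\rangle_z$. Each conditional law is admissible with $n-1$ spins, and $\|\pi_1^\pm\|_{V,1}\le2\pi_1^\pm(0)$. Thus (S3) and (S6) give the first part of (S5). The second part follows by expanding $f(Y-z)$ and $\nabla f(Y-z)$ in powers of $z$ and using $16r\le R$. ∎

The next lemma is the central estimate. Its leading constant depends on neither $\Gamma$ nor $\|A\|$.

**Lemma S3.** *For $0\le l\le N$ and every polynomial $f$,*
$$\|\nabla\Psi_f\|_{W^l}\le2\|\Psi_{\nabla f}\|_{W^l}+e^{-60L}\frac{r^l}{l!}[f].$$
*Furthermore, H2($n$) holds.*

*Proof.* Write $v=W^l$, $\Psi=\Psi_f$ and $u=\Psi_{\nabla f}$. Define
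$$\gamma_i(z)=\operatorname{Cov}_z(f(Y-z),x_i),\qquad\beta_i=a_i\cdot\nabla\Psi,\qquad D_i=4\pi_i^+(0)\pi_i^-(0).$$
Differentiation gives $\nabla\Psi=A\gamma-u$. By (S5) and admissibility,
$$\|\gamma\|_{4r}+\|\beta\|_{4r}\le e^L\Gamma[f].\tag{S7}$$

Let $\psi$ be the function $\Psi_f$ for the system with spin $i$ deleted. Computing $\langle f(Y-z)\mid x_i=\pm1\rangle_z$ in two ways gives
$$\psi(z\mp a_i)=\Psi(z)\pm\frac{\gamma_i(z)}{2\pi_i^\pm(z)}.$$
Eliminate $\psi$ and multiply by $D_i/2$. This yields the exact identity
$$\frac{D_i}2\int_{-1}^1\beta_i(z+ta_i)\,dt+\pi_i^-(0)\,(q_i^+\gamma_i)(z+a_i)+\pi_i^+(0)\,(q_i^-\gamma_i)(z-a_i)=0.\tag{S8}$$
Remove the shifts with (S4), and the factors $q_i^\pm$ with (S3) and Lemma S2. Since $v_m\le\Lambda r^{m+l}/l!$, we obtain
$$\|\gamma_i+D_i\beta_i\|_v\le C\varepsilon\left(\|\gamma_i\|_v+D_i\|\beta_i\|_v\right)+C\Lambda2^{-N}\frac{r^l}{l!}\left(\|\gamma_i\|_{4r}+\|\beta_i\|_{4r}\right).\tag{S9}$$

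The variances $D_i$ may be tiny, so put $\tilde D_i=D_i+\varepsilon^2e^{-L}$. Define
$$\mathcal N^2=\sum_i\Big(\frac{\|\gamma_i\|_v^2}{\tilde D_i}+\tilde D_i\|\beta_i\|_v^2\Big)+\|\nabla\Psi\|_v^2,\qquad\mathcal E^2=\sum_i\frac{\|\gamma_i+\tilde D_i\beta_i\|_v^2}{\tilde D_i}.$$
Replacing $\tilde D_i$ by $D_i$ in the numerators changes $\mathcal E$ by at most $\varepsilon e^{-L/2}\|\beta\|_v\le\varepsilon\|\nabla\Psi\|_v$. Thus (S7) and (S9) give
$$\mathcal E\le C\varepsilon\mathcal N+e^{-65L}\frac{r^l}{l!}[f].$$
On the other hand, in the inner product belonging to $\|\cdot\|_v$,
$$2\sum_i(\gamma_i,\beta_i)_v=2(\nabla\Psi+u,\nabla\Psi)_v\ge\|\nabla\Psi\|_v^2-\|u\|_v^2.$$
Expanding the square in $\mathcal E^2$ shows that $\mathcal N\le\mathcal E+\|u\|_v$. Taking $C\varepsilon\le1/2$ proves the stated inequality.

Apply it with $l=0$ and $f(y)=a\cdot(y-\mathbb EY)$. With $\sigma^2=\|\operatorname{Cov}(Y)\|$, it reads
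$$\|p_a\|_W\le\left(2+e^{-60L}(\sigma+R)\right)|a|.$$
For a top eigenvector $a$, the left side is at least $(\sigma^2-1)|a|$. Hence $\sigma^2\le4$, and H2($n$) follows. ∎

For a polynomial $G$, let $\Phi_k(G)$ be the $k$th Taylor coefficient of
$$\Phi_G(z)=\frac{\mathbb E\,G(X)e^{z\cdot X}}{\mathbb E\,e^{z\cdot X}}=\langle\bar G(Y+z)\rangle_z.$$
We regard it as a function of the field $h$.

**Lemma S4.** *For $0\le k<L$, we have $|\nabla_h\Phi_k(G)|\le e^{2L}R^{-k}s(G)$, where*
$$s(G)=\sum_m\frac{(2R)^m}{m!}|\mathbb E\nabla^mG(X)|+e^{-15L}\|G\|_2\le e^{5L}\|G\|_2.$$

*Proof.* The bound on $s(G)$ follows from (S1). Put $y_l=\|\Psi_{\nabla^l\bar G}\|_{W^l}$. The weights were chosen so that $\|F-F(0)\|_{W^l}=\|\nabla F\|_{W^{l+1}}$. For $l<N$, Lemma S3 therefore gives
$$y_l\le\frac{R^l}{l!}|\mathbb E\nabla^lG(X)|+2y_{l+1}+e^{-60L}\frac{r^{l+1}}{(l+1)!}[\nabla^l\bar G].$$
By (S5), $y_N\le8\Gamma\Lambda r^N[\nabla^N\bar G]/N!$. Iterate the recursion and use (S2). The error terms, including $2^Ny_N$, total at most
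$$Ce^{2L}\left(re^{-60L}+\Gamma\Lambda2^{-N}\right)\sum_l\frac{(4\sqrt2r)^l}{\sqrt{l!}}\,\|G\|_2\le e^{-15L}\|G\|_2.$$
Thus $y_l\le s(G)$ for all $l\le N$.

Let $\Theta(z,y)=\langle\bar G(Y-z+y)\rangle_z$. For $k+l\le L$, the bound on $y_l$ implies
$$|\nabla_z^k\nabla_y^l\Theta(0,0)|\le(k+l)!\,R^{-k-l}s(G).$$
We also have
$$A\nabla_h\Phi_G(z)=\operatorname{Cov}_z(\bar G(Y+z),Y)=\big((\nabla_z+\nabla_y)\Theta\big)(z,2z).$$
For $k<L$, the $k$th Taylor coefficient of the right side has norm at most $2\cdot3^k(k+1)R^{-k-1}s(G)$. Multiplying by $\sqrt{2/\delta}$ proves the lemma. ∎

We now use stochastic localization (Eldan, 2013). Draw $x\sim\mu_h$ and put $h_t=h+tx+B_t$. The posterior law of $x$ at time $t$ is $\mu_{h_t}$, which converges to the point mass at $x$. The process $h_t$ is a diffusion with generator
$$\mathcal A=\tfrac12\Delta_h+(\mathbb E_hx)\cdot\nabla_h.$$
This generator annihilates every function of the form $h\mapsto\mathbb E_hg$.

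**Lemma S5.** *For $k<L$, let $I(t)$ be the root mean square of $\nabla_h\Phi_k(G)$ evaluated at $h_t$. Then*
$$\int_0^\infty I(t)\,dt\le e^{11L}R^{-k}\|G\|_2.$$

*Proof.* Lemma S4 gives $I(t)\le e^{7L}R^{-k}\|G\|_2$ for all $t$. We also need a bound that decays, and a very crude one suffices.

By H2($n$), every admissible system with $n$ spins has $\operatorname{Cov}(x)\preceq(8/\delta)I$. For $t\in[0,1]$, the matrix $tA^\top A+(1-t)(\delta/2)I$ is the Gram matrix of such a system. Apply Lemma S1 with $J=-e^LI$, which gives a product law, and $P=e^LI-A^\top A$. It follows that
$$\text{every admissible system with $n$ spins satisfies (1) with }C_*=\exp(e^{2L}).\tag{S10}$$

The sign of $(h_t-h)_i$ predicts $x_i$ with mean square error at most $2e^{-t/2}$, conditionally on $x$. Let $x^i$ denote $x$ with spin $i$ flipped. The variance form of (S10) gives
$$\mathbb E\operatorname{Var}_{h_t}g\le\exp(e^{2L}-t/2)\sum_i\mathbb E|g(x^i)-g(x)|^2.$$

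Take $g_l(x)=\nabla^l\bar G(Ax)$. For any tensor $T$ and $m\ge1$, admissibility gives $\sum_i|T(a_i^{\otimes m})|^2\le e^L|T|^2$. By Taylor's formula and (S1),
$$\Big(\sum_i\mathbb E|g_l(x^i)-g_l(x)|^2\Big)^{1/2}\le e^{L/2}\sum_{m\ge1}\frac{2^m\sqrt{(l+m)!}}{m!}\|G\|_2\le Ce^{L/2}2^{l/2}\sqrt{l!}\,\|G\|_2.$$

Finally, $\Phi_G(z)=\sum_l\langle g_l\rangle_z\cdot z^{\otimes l}/l!$ and $A\nabla_h\langle g_l\rangle_z=\nabla_z\langle g_l-\mathbb Eg_l\rangle_z$. At every field, (S5) therefore implies
$$|\nabla_h\Phi_k(G)|\le e^L\Gamma\sum_l\frac{(\operatorname{Var}_hg_l)^{1/2}}{l!}.$$
The last three displays give $I(t)\le Ce^{2L}\Gamma\exp(e^{2L}/2-t/4)\|G\|_2$. Use the uniform bound for $t\le e^{3L}$ and this bound afterwards. ∎

*Proof of Proposition 3.4.* It remains to prove H1($n$). Let $\Gamma_n$ be the least constant that can replace $\Gamma$ in (3), over all $j\le L$ and all admissible systems with $n$ spins.

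This constant is finite. Any two values of $Y$ are within distance $2n$, and Cauchy–Schwarz gives $|\nabla\bar F(y)|^2\le e^{|y-Y|^2}\mathbb E_\xi|\nabla F(Y+\xi)|^2$. Together with the Gaussian Poincaré inequality, this shows that $X$ has Poincaré constant at most $1+2n^2e^{4n^2}$. Iterating bounds $\Gamma_n$.

Fix $j\le L$ and scalar polynomials $F,G$. Define
$$\mathcal R(h)=\mathbb E_h[F(X)G(X)]-\sum_{k<j}\mathbb E_h\nabla^kF(X)\cdot\Phi_k(G).$$
Let $Q_T$ be the Appell polynomials at the field $h$, defined as in Lemma S2, and put
$$F^\circ=F-\sum_{k<j}Q_{\mathbb E_h\nabla^kF(X)}.$$
Then $\mathcal R(h)=\mathbb E_h[F^\circ(X)G(X)]$, and $\mathbb E_h\nabla^kF^\circ(X)=0$ for $k<j$. If $F$ has degree less than $j$, this forces $F^\circ=0$. So subtracting from $F$ any fixed polynomial of degree less than $j$ leaves the entire function $\mathcal R$ unchanged.

To compute $\mathcal A\mathcal R$ at a given field, we may thus replace $F$ by the polynomial $F^\circ$ of that field, and hold it fixed while differentiating. The terms containing $\mathcal A\Phi_k(G)$ then vanish, leaving
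$$\mathcal A\mathcal R=-\sum_{k<j}\nabla_h\Phi_0(\nabla^kF^\circ)\cdot\nabla_h\Phi_k(G).$$

Put $m_0=j-k$. At this field, $\mathbb E\nabla^{m+k}F^\circ(X)$ vanishes for $m<m_0$. For $m\ge m_0$, its norm is at most $\sqrt{(m-m_0)!}\,\|\nabla^jF\|_2$ by (S1). Also $\|\nabla^kF^\circ\|_2\le\Gamma_nR^{-m_0}\|\nabla^jF\|_2$. Since
$$\sum_{m\ge m_0}\frac{(2R)^m\sqrt{(m-m_0)!}}{m!}\le\frac{(2R)^{m_0}}{m_0!}\sqrt2e^{4L}\le e^{7L}R^{-m_0},$$
Lemma S4 gives
$$|\nabla_h\Phi_0(\nabla^kF^\circ)|\le e^{2L}\left(e^{7L}+e^{-15L}\Gamma_n\right)R^{k-j}\|\nabla^jF\|_2,$$
with the norm taken at that field.

The function $\mathcal R$ is a polynomial in the probabilities $\mu_h(x)$, so it is bounded with bounded derivatives. Itô's formula, Cauchy–Schwarz and Lemma S5 give, for every $t$,
$$|\mathcal R(h)-\mathbb E\mathcal R(h_t)|\le Le^{13L}\left(e^{7L}+e^{-15L}\Gamma_n\right)R^{-j}\|\nabla^jF\|_2\|G\|_2.$$

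Now let $G=F$ satisfy the hypotheses of (3) at the initial field, so that $\mathcal R(h)=\|F\|_2^2$. By bounded convergence and (S1),
$$\lim_{t\to\infty}\mathbb E\mathcal R(h_t)=\mathbb E\sum_{k\ge j}\frac{|\nabla^k\bar F(Y)|^2}{k!}\le\frac{\|\nabla^jF\|_2\|F\|_2}{\sqrt{j!}}.$$
Divide by $\|F\|_2$ and take the supremum to obtain
$$\Gamma_n\le e^{L/2}+Le^{20L}+Le^{-2L}\Gamma_n.$$
Hence $\Gamma_n\le e^{22L}$. This completes the induction. ∎

### S-2.2 The covariance bound

*Proof of Proposition 3.5.* First take an admissible system with $h=0$, so that $D_i=1$ and $\mathbb EY=0$. Given $b\in\mathbb R^n$, choose $w$ with $A^\top w=b$ and $|w|\le\sqrt{2/\delta}\,|b|$. Use the notation of Lemma S3 with $f(y)=w\cdot y$. Then
$$\gamma(0)=\operatorname{Cov}(x)b,\qquad\beta=A^\top A\gamma-b,\qquad[f]\le(2+R)|w|.$$
By (S7) and (S9),
$$\|\gamma+\beta\|_W\le C\varepsilon(\|\gamma\|_W+\|\beta\|_W)+|b|.$$
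Also $(\gamma,\beta)_W\ge-|b|\,\|\gamma\|_W$. Expanding $\|\gamma+\beta\|_W^2$ therefore gives $\|\gamma\|_W+\|\beta\|_W\le C|b|$.

Evaluate (S8) at $z=0$. For $|t|\le1$, we have
$$|F(ta_i)-F(0)|\le\sum_{k\ge1}(\sqrt\delta/r)^k\|F\|_W\le\frac{2\varepsilon}N\|F\|_W.$$
Applying this to $\beta_i$ and $q_i^\pm\gamma_i$ shows that $|\gamma(0)+\beta(0)|\le C\varepsilon|b|/N\le|b|/L$. But $\gamma(0)+\beta(0)=(I+A^\top A)\gamma(0)-b$. Hence $\operatorname{Cov}(x)\preceq(1+1/L)I$ at zero field.

For general fields we use duplicate variables (Ginibre, 1970). Let $x,x'$ be independent samples from $\mu_{-M,h}$, and let $T=\{i:x_i\ne x_i'\}$. Given $T$ and $x_{T^c}$, all linear terms cancel, and $x_T$ has weight $\exp(-x_T^\top M_Tx_T)$. This is the zero-field admissible system with Gram matrix $2M_T+(\delta/2)I$. Since $\mathbb P(i\in T)=\operatorname{Var}(x_i)/2$,
$$\operatorname{Var}(b\cdot x)=2\,\mathbb E(b_T\cdot x_T)^2\le2(1+1/L)\,\mathbb E|b_T|^2=(1+1/L)\sum_ib_i^2\operatorname{Var}x_i.\qquad∎$$

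### S-2.3 Tensorization of entropy

The next lemma uses the method of random restriction and factorization of Bourgain, Kashin and Tzafriri; see Tropp (2009). We need the Grothendieck–Pietsch theorem (Tropp, 2009, Theorem 2.2): for every real matrix $U$ there is a probability vector $p$ such that
$$|Uy|^2\le2\|U\|_{\infty\to2}^2\sum_jp_jy_j^2\qquad\text{for all }y.$$

**Lemma S6.** *Let $H$ be symmetric with zero diagonal, and let $\rho$ be a probability vector. Let $S$ contain each index independently with probability $\theta$. There is a set $B=B(S)\subseteq S$ such that $\|H_{S,S\setminus B}\|\le1/16$ and $\mathbb E\rho(B)\le C\theta^2\|H\|^2$.*

*Proof.* Put $U=H\operatorname{diag}(\sqrt\rho)$ and $Z=\|U_{S,S}\|_{\infty\to2}$. For a uniformly random set $T$, we have $U=4\,\mathbb E\,\Pi_TU\Pi_{T^c}$, where $\Pi_T$ is the coordinate projection. Hence $\|Z\|_2\le4\|Z'\|_2$, where $Z'=\|U_{S,S'}\|_{\infty\to2}$ and $S'$ is an independent copy of $S$.

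Condition on $S$, and let $u_j$ be the columns of $\Pi_SU$. Then
$$Z'=\sup_{|w|\le1}\sum_{j\in S'}|w\cdot u_j|.$$
For each $w$, the mean of the sum is at most $\theta\|H\|$. By symmetrization and contraction (Ledoux and Talagrand, 1991, Lemma 6.3 and Theorem 4.12), the supremum of the absolute centered sum has $L^2$ norm at most $4(\theta\sum_j|u_j|^2)^{1/2}$. Since $\mathbb E\sum_j|u_j|^2\le\theta\|H\|^2$, we get $\|Z\|_2\le20\theta\|H\|$.

Apply the Grothendieck–Pietsch theorem to $U_{S,S}$, and set $B=\{j\in S:\rho_j\le512Z^2p_j\}$. Then $\rho(B)\le512Z^2$. On $S\setminus B$ we have $2Z^2p_j/\rho_j<1/256$, which gives the norm bound. ∎

*Proof of Theorem 3.1.* Take $L=\lfloor c_0/(4\kappa)\rfloor$. If $c$ is small enough, then $L$ is as large as required above, $1/L\le\kappa/c$, and $M$ satisfies the hypotheses of Proposition 3.5. By that proposition and Lemma S1, it suffices to treat $P=0$.

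Let $C_n$ be the best constant in (1) over all models of Proposition 3.5 with at most $n$ spins. This class is closed under conditioning on spins, and $C_n$ is finite by (S10).

We first derive entropic independence in the sense of Anari et al. (2022):
$$\sum_i\operatorname{Ent}\mathbb E[f\mid x_i]\le(1+1/L)\operatorname{Ent}f.\tag{S11}$$
Assume $f>0$ and $\mathbb Ef=1$, and let $m=\mathbb E[fx]$. Then $\operatorname{Ent}f\ge\mathcal I(m)$, where $\mathcal I$ is the Legendre transform of $u\mapsto\log\mathbb Ee^{u\cdot x}$. The Hessian of $\mathcal I$ is the inverse covariance of the tilt with mean $m$. By Proposition 3.5, it dominates $(1+1/L)^{-1}\operatorname{diag}(1/(1-m_i^2))$. The left side of (S11) is a function of $m$ with Hessian $\operatorname{diag}(1/(1-m_i^2))$. Both functions vanish together with their gradients at $m=\mathbb Ex$, which proves (S11).

Let $S$ be as in Lemma S6, and put $g(\theta)=\mathbb E\operatorname{Ent}_Sf$. The chain rule and (S11), applied conditionally on $x_{S^c}$, give
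$$\theta g'(\theta)=\mathbb E\sum_{i\in S}\left(\operatorname{Ent}_Sf-\operatorname{Ent}_{S\setminus i}f\right)\le(1+1/L)g(\theta).$$
With $\theta=e^{-3L}$, it follows that $\operatorname{Ent}f\le e^3g(\theta)/\theta$.

For nonconstant $f$, apply Lemma S6 to the off-diagonal part $H$ of $M$, with $\rho_i$ proportional to $\operatorname{Ent}_if$. Pad $M_B$ and $H_B$ with zeros to matrices on $S$. Then $\|H_S-H_B\|\le1/8$. Off the diagonal,
$$-M_S=-M_B+P',\qquad\text{where}\qquad0\preceq P'=I/8-H_S+H_B\preceq I/4.$$
A model with interaction $-M_B$ is a product of a model on $B$ and independent spins. Its covariance is at most $2I$ under every field. Apply Lemma S1 conditionally on $x_{S^c}$ and average to obtain
$$\operatorname{Ent}_Sf\le2\sum_{i\in S\setminus B}\operatorname{Ent}_if+2C_n\sum_{i\in B}\operatorname{Ent}_if.$$
Since $\|H\|\le e^L$, averaging over $S$ gives
$$g(\theta)\le2\left(\theta+CC_n\theta^2e^{2L}\right)\sum_i\operatorname{Ent}_if.$$
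Hence $C_n\le2e^3(1+Ce^{-L}C_n)$, and $C_n\le100$ for large $L$. ∎

## S-3 Proofs in Section 3.2

*Proof of Theorem 3.6.* Notation is local to this section. Choose a rational $\lambda$ between $12.4/\log K$ and $12.6/\log K$. Let $k$ be the largest odd integer at most $K$. For large $K$, we have $\lambda\le1/2$ and $k\ge e^{12/\lambda}$.

**A parity effect.** Let $S$ be a sum of $k$ independent uniform signs, and put $p(t)=\mathbb Ee^{-\lambda(S-t)^2/2}$. We claim that $p''(0)>0$.

Let $g(y)=y^2e^{-y^2/(2\lambda)}$. By Fourier inversion, $-p''(0)$ is a positive multiple of
$$\int_{\mathbb R}g(y)\cos^ky\,dy=\int_{-\pi/2}^{\pi/2}\Big(g(s)+2\sum_{j\ge1}(-1)^jg(j\pi+s)\Big)\cos^ks\,ds.$$
On $[\pi/2,\infty)$, the function $g$ decreases and satisfies $g(y+\pi)\le g(y)/2$. So the bracket is at most $s^2-g(3\pi/2)<s^2-1/k$. Integration by parts on $[-\pi/2,\pi/2]$ gives
$$\int\cos^ks\,ds=k\int s\tan s\,\cos^ks\,ds\ge k\int s^2\cos^ks\,ds.$$
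This proves the claim. Thus $0$ is not a maximizer of the even function $p$, and its largest maximizer $t_0$ lies in $(0,k]$.

**The gadget.** Take $m$ groups of $k$ spins, with sums $S_1,\dots,S_m$, and put $\varphi=m^{-1}\sum_uS_u$. Give a configuration the weight
$$\exp\Big(-\frac\lambda2\sum_u(S_u-\varphi)^2\Big).$$
The corresponding matrix $M$ is positive semidefinite, with norm $\lambda k$ and constant diagonal below $\lambda$. So the zero-diagonal interaction has spectrum in $[-K/2,\lambda]$.

Adjoin a variable $t$ that is conditionally $\mathcal N(\varphi,1/(\lambda m))$. Its marginal density is proportional to $p(t)^m$. For any fixed $\eta>0$, Laplace's method and the Gaussian tail of $t-\varphi$ give $\gamma>0$ such that, as $m\to\infty$,
$$\mathbb P(|\varphi|>t_0+\eta)\le e^{-\gamma m},\qquad\mathbb P(|\varphi\mp t_0|\le\eta)\ge e^{-o(m)}.\tag{S12}$$
In the same way, $\varphi$ lies in a small fixed neighborhood of $0$ with probability $e^{-\Omega(m)}$. The law of $\varphi$ is symmetric, and one update changes it by at most $2/m$. The set $\{\varphi>0\}$ therefore has conductance $e^{-\Omega(m)}$, which proves (a).

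**The reduction.** We encode cuts by the phases of gadgets, following Sly (2010) and Galanis et al. (2024). Take a cubic graph with $\nu$ vertices and edge set $E$, and place an independent gadget at each vertex. Tilt their joint law by $e^{\beta mQ(\varphi)}$, where
$$Q(\varphi)=-\sum_{uv\in E}\varphi_u\varphi_v.$$
This adds a zero-diagonal interaction of norm at most $3\beta k$. Given $\eta$, choose a rational $\beta>0$ with $3\beta k\le0.4/\log K$ and $3\beta k^2\le\gamma$. The spectrum then lies in the required interval, and each row has at most $4mk$ nonzero entries.

Let $Q^*=\max_{\sigma\in\{\pm1\}^\nu}Q(\sigma)$. The function $Q$ is $3k$-Lipschitz in each coordinate on $[-k,k]^\nu$. By (S12), the normalizing constant of the tilt is at least
$$\exp\left(\beta m(t_0^2Q^*-3k\eta\nu)-o(m)\nu\right).$$

Let $\hat\varphi$ be $\varphi$ clipped coordinatewise to $[-t_0,t_0]$. Let $b$ count the vertices with $|\varphi_v|>t_0+\eta$. Then
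$$Q(\varphi)\le Q(\hat\varphi)+3k\eta\nu+3k^2b.$$
Before tilting, (S12) gives $\mathbb Ee^{3\beta k^2mb}\le2^\nu$. So under the tilted law,
$$\mathbb P\left(Q(\hat\varphi)\le t_0^2Q^*-7k\eta\nu\right)\le\left(2e^{-\beta k\eta m+o(m)}\right)^\nu\le\frac14,$$
once $m$ is a large constant depending only on $K$ and $\eta$.

Since $Q$ is affine in each coordinate, we can round $\hat\varphi/t_0$ to a sign vector $\sigma$ without decreasing $Q$. The value $Q(\sigma)$ is twice the size of the cut minus $|E|$. A sampler with error $1/4$ would thus find, with probability at least $1/2$, a cut within $4k\eta\nu/t_0^2$ of the maximum.

The maximum cut has at least $3\nu/4$ edges. On cubic graphs it is NP-hard to approximate within some constant factor (Alimonti and Kann, 2000). Taking $\eta$ small proves (b). ∎

## S-4 Proofs in Section 5

*Proof of Corollary 5.1.* Let $x,x'$ be independent posterior samples, and let $\sigma$ be an independent vector of uniform signs. Obtain $(y,y')$ from $(x,x')$ by exchanging the $i$th coordinates whenever $\sigma_i=-1$. Given $(y,y')$, the vector $\sigma$ has weight
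$$\exp\Big(-\frac14\Big|\sum_i\sigma_i\big(t_i(y_i)-t_i(y_i')\big)\Big|^2\Big).$$
This is a zero-field model satisfying Assumption 1 with $P=0$. By its symmetry, $f(x)$ and $f(x')$ have the same conditional law. The variance form of Theorem 3.1 gives
$$\operatorname{Var}f=\tfrac12\mathbb E\big(f(x)-f(x')\big)^2\le2\,\mathbb E\operatorname{Var}(f(x)\mid y,y')\le200\sum_i\mathbb E\operatorname{Var}(f(x)\mid y,y',\sigma_{-i}).$$
The triple $(y,y',\sigma_{-i})$ determines $x_{-i}$. Hence the right side is at most $200\sum_i\mathbb E\operatorname{Var}(f\mid x_{-i})$, which is the claimed spectral gap. ∎
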